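\documentclass[10pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\swapnumbers
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem*{lem*}{Lemma}
\newtheorem*{prop*}{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\theoremstyle{remark}
\newtheorem*{rems*}{Remarks}

\DeclareMathOperator{\GLC}{GLC}
\DeclareMathOperator{\LLC}{LLC}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Hck}{Hck}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
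\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\semis}{\mathrm{ss}}
\newcommand{\Fss}{\mathrm{F}}
\newcommand{\La}{\Lambda}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fg}{\widehat{\mathfrak{g}}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\LL}[1]{{}^L{#1}}

\title{Local-global compatibility without semisimplification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Pi$ be an automorphic representation of a connected reductive group over a global function field. We show that V.~Lafforgue's parameter of $\Pi$ is the semisimplification of a global parameter whose localizations are the local Langlands parameters of $\Pi$, monodromy included. This holds away from one freely chosen place and from a conjecturally empty set of places where Frobenius is not semisimple. The first exception is necessary in general, but disappears once $\Pi$ has two tempered components outside that set. Removing the second would prove the semisimplicity of Frobenius on irreducible local systems. We also characterize the local correspondence in purely algebraic terms. The main tool is a support theorem for geometric Eisenstein series on the Fargues--Fontaine curve.
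\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Let $G$ be a connected reductive group over a global function field $F$ with adele ring $\bA$. V.~Lafforgue \cite{Laf18} attaches to each cuspidal automorphic representation $\Pi$ of $G(\bA)$ a semisimple parameter $\GLC(\Pi)$ of the Weil group $W_F$. For each place $v$, Fargues--Scholze \cite{FS21} attach to $\Pi_v$ a semisimple parameter $\LLC^{\semis}(\Pi_v)$ of the local Weil group $W_v$. Li-Huerta \cite[Theorem A]{LH23} proved that
\begin{equation}\label{eq:ss}
(\GLC(\Pi)|_{W_v})^{\semis}=\LLC^{\semis}(\Pi_v).\tag{$\dagger$}
\end{equation}
Following Gan--Harris--Sawin \cite{GHS21}, he deduced that $\LLC^{\semis}$ lifts to a correspondence $\LLC$ that includes a monodromy operator \cite[Theorem B]{LH23}.

As noted in \cite{GL17,LH23}, Equation \eqref{eq:ss} becomes false if one erases the semisimplifications. For example, let $\Pi$ be the trivial representation of the units of a quaternion division algebra. Then $\GLC(\Pi)=|\cdot|^{1/2}\oplus|\cdot|^{-1/2}$ is everywhere unramified, while $\LLC(\Pi_v)$ has nonzero monodromy at the places where the algebra ramifies. But this example can be repaired. Choose an element of $F^\times$ whose zeros and poles are exactly these places. Its Kummer class defines a nonsplit extension of $|\cdot|^{-1/2}$ by $|\cdot|^{1/2}$, and this extension localizes to $\LLC(\Pi_v)$ at every $v$.

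We prove that such a repair is possible for all groups and all automorphic representations, cuspidal or not. Any automorphic $\Pi$ is a constituent of a representation induced from a cuspidal representation of a Levi subgroup. We call the resulting homomorphism $\sigma:W_F\to\LL G$ a \emph{semisimple parameter of $\Pi$}; when $\Pi$ is cuspidal, $\GLC(\Pi)$ is one. By L.~Lafforgue \cite{Laf02}, the irreducible constituents of $\Ad\circ\sigma$ are pure. Write $\fu$ for the sum of those of weight at most $-2$. We call a place $v$ \emph{regular} if $\fu|_{W_v}$ is Frobenius-semisimple. The semisimplicity conjecture predicts that all places are regular. This is clear when $\fu$ is a sum of twists of representations with finite image, and in particular when $\fu=0$. Write $(-)^{\Fss}$ for Frobenius-semisimplification.

\begin{thmA}
Let $\Pi$ be an automorphic representation of $G(\bA)$, and let $\sigma$ be a semisimple parameter of $\Pi$.
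\begin{enumerate}[a)]
\item For any place $w$, there exists a parameter $\wt\sigma:W_F\to\LL G$ with semisimplification $\sigma$ such that
\begin{equation}\label{eq:full}
(\wt\sigma|_{W_v})^{\Fss}=\LLC(\Pi_v)\tag{$\ddagger$}
\end{equation}
at every regular place $v\neq w$.
\item If $\Pi_v$ is essentially tempered at two regular places, then $\wt\sigma$ can be chosen so that Equation \eqref{eq:full} holds at every regular place.
\end{enumerate}
\end{thmA}

There is no hypothesis on the characteristic or on the ramification of $G$ and $\Pi$.

\begin{rems*}\hfill
\begin{enumerate}[(1)]
\item The place $w$ is needed in a), and one tempered component is not enough in b), already for $\GL_2$. If a) held without the word ``regular'', then Frobenius elements would act semisimply on every irreducible local system on a curve over a finite field. See Proposition \ref{ss:optimal}.
\item When $\sigma$ is pure of weight $0$, we have $\wt\sigma=\sigma$. So in this case $(\sigma|_{W_v})^{\Fss}=\LLC(\Pi_v)$ and $\Pi_v$ is tempered for all $v$; see \ref{ss:pure}.
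\item The parameter $\wt\sigma$ is usually not unique, and we do not show that it occurs in the cohomology of shtukas. We also do not know whether $w$ can always be dispensed with when $\Pi$ is cuspidal.
\end{enumerate}
\end{rems*}

The closest earlier results are \cite{LH23} and its analogue by Genestier--Lafforgue \cite{GL17}, neither of which sees monodromy. Arthur parameters for cusp forms on split groups are constructed by Gaitsgory--Lafforgue--Raskin \cite{GLR26} in the everywhere unramified case, and in the preprints \cite{OAI26a,OAI26b} for semisimple groups at any level. These works do not compare the parameter with the ramified components of $\Pi$. The preprint \cite{OAI26c} treats temperedness at ramified places for globally generic representations of split adjoint exceptional groups. We do not use the last four papers. The idea that nontempered automorphic representations should give nonsplit extensions goes back to Harder \cite{Har93} and Bella\"iche--Chenevier \cite{BC04} over number fields.

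Theorem A has local companions. Let $G$ now be a group over a local field of positive characteristic. Say that a parameter $\varphi$ is \emph{adapted} to an irreducible representation $\pi$ if, for every parabolic subgroup $P$ and every constituent $\tau$ of the Jacquet module $r_P(\pi)$, a conjugate of $\varphi$ lands in $\LL P$ and its Levi part has semisimplification $\LLC^{\semis}(\tau)$. Order the parameters with a given semisimplification by closure of monodromy orbits.

\begin{thmB}
The parameter $\LLC(\pi)$ is the largest Frobenius-semisimple parameter adapted to $\pi$. In particular, it depends on the isomorphism $\ov{\mathbb Q}_\ell\cong\mathbb C$ used to define it only through the resulting square root of the residue cardinality.
\end{thmB}

This yields the triangularity of standard modules predicted by Vogan \cite{Vog93}.

\begin{thmC}
If $\pi$ is a constituent of $i_P(\tau)$ for an irreducible $\tau$, then $\LLC(\tau)\leq\LLC(\pi)$ as parameters for $G$. If $i_P(\tau)$ is a standard module, then equality holds only for its Langlands quotient. Consequently, a standard module whose parameter has open monodromy orbit is irreducible.
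\end{thmC}

The proof of Theorem A has an automorphic half and a Galois half. The automorphic half shows that $\sigma|_{W_v}$ is adapted to $\Pi_v$. Applied to the Langlands data of $\Pi_v$, this gives $(\sigma|_{W_v})^{\Fss}\leq\LLC(\Pi_v)$, which is a form of the closure ordering expected of Arthur packets \cite{CFMMX22,HLLZ}.

By a construction of Drinfeld and Lafforgue--Zhu \cite{LZ18}, the cohomology of shtukas forms a module over the ring of functions on the space of all parameters, semisimple or not. By \cite{LH26}, its restriction to $W_v$ is computed by Hecke operators on $\Bun_G$. So it suffices to bound the support of a parabolically induced representation in the space of local parameters. We view it as a geometric Eisenstein series and use the semi-infinite filtration of Hecke operators, as in \cite{BG02,FS21,Ham22}. The top steps of these filtrations make the twists of an Eisenstein series into a graded module over the coordinate ring of a flag variety of $\wh G$. Weil equivariance forces this module to live on flags fixed by the parameter, or else on the vertex of the cone, and we rule out the vertex by resolving the powers of the irrelevant ideal. This use of highest weight arrows and Pl\"ucker relations is modelled on Arkhipov--Bezrukavnikov \cite{AB09}.

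The Galois half raises the monodromy at all places at once. By Deligne's purity theorem, a transverse slice to the monodromy orbit of $\sigma|_{W_v}$ lies in $\fu$. Hence $\LLC(\Pi_v)$ comes from a local cocycle valued in $\exp\fu$. A weight argument shows that a single linear reciprocity law is the only obstruction to globalizing these cocycles. One free place, or two tempered ones, is enough to satisfy it.

\subsection*{Outline}
In \S\ref{s:parameters}, we relate adapted parameters to the closure ordering. In \S\ref{s:eisenstein}, we prove the support theorem for Eisenstein series, and in \S\ref{s:jacquet}, we apply it to automorphic representations. In \S\ref{s:mixed}, we construct non-semisimple global parameters. We prove Theorem A in \S\ref{s:lgc}, and Theorem B and Theorem C in \S\ref{s:applications}.

\subsection*{Notation}
Let $\La=\ov{\mathbb Q}_\ell$, where $\ell$ differs from the characteristic. Fix an isomorphism $\La\cong\mathbb C$, which we use to define weights, temperedness, and square roots. Write $|\cdot|$ for the cyclotomic character of a local or global Weil group; it has weight $-2$. We fix an isomorphism $\mathbb Z_\ell(1)\cong\mathbb Z_\ell$.

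We take $\LL G=\wh G\rtimes Q$, where $Q$ is the Galois group of a finite extension splitting $G$, and we write $\fg=\Lie\wh G$. A \emph{parameter} is a continuous homomorphism over $Q$ from a Weil group to $\LL G(\La)$ that is defined over a finite extension of $\mathbb Q_\ell$ and, in the global case, is unramified almost everywhere. Conjugation is by $\wh G(\La)$, and equalities of parameters are up to conjugation. Parabolic induction $i_P$ and Jacquet modules $r_P$ are normalized. A \emph{constituent} is an irreducible subquotient.

\section{Adapted parameters}\label{s:parameters}
This section is elementary. After fixing conventions on local parameters, we show that being adapted is preserved by parabolic induction and bounds the monodromy. Here and in \S\ref{s:eisenstein}, $G$ is a connected reductive group over a local field $E$ of positive characteristic.

\subsection{}\label{ss:WD}
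Choose a geometric Frobenius $\Fr$ in $W_E$, and write $t$ for the $\ell$-adic tame character of inertia. For a semisimple parameter $\lambda$, write $H_\lambda$ for its centralizer in $\wh G$, and set
\[
\cV_\lambda=\{N\in\fg\mid\Ad\lambda(\gamma)N=|\gamma|N\text{ for all }\gamma\in W_E\}.
\]
Every parameter has the form
\[
\varphi(\Fr^nx)=\lambda(\Fr^nx)\,u^n\exp(t(x)N)\qquad(n\in\mathbb Z,\ x\text{ in inertia}),
\]
where $\lambda=\varphi^{\semis}$, the element $N$ lies in $\cV_\lambda$, and $u$ is a unipotent element of $H_\lambda$ fixing $N$. We write $\varphi=(\lambda,u,N)$ and $\varphi^{\Fss}=(\lambda,1,N)=(\lambda,N)$. Any algebraic subgroup containing the image of $\varphi$ contains the images of $\lambda$ and $\varphi^{\Fss}$. Write $(\lambda,N)\leq(\lambda,N')$ if $N$ lies in the closure of $H_\lambda\cdot N'$. This gives a partial order on conjugacy classes.

We can extend $N$ to an $\mathfrak{sl}_2$-triple $(N,h,N^-)$ such that $\lambda$ fixes $h$ and scales $N^-$ by $|\cdot|^{-1}$ \cite[\S2.1]{GR10}. The parameter is \emph{tempered} if $\gamma\mapsto\lambda(\gamma)|\gamma|^{-h/2}$ is bounded.

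\subsection{}\label{ss:LLC}
The correspondence $\LLC^{\semis}$ is compatible with twisting by characters and with parabolic induction \cite[Theorem IX.0.5]{FS21}. Let $P=MU$ be a parabolic subgroup, and let $\xi_P$ be the determinant of $M$ on $\Lie U$. Twisting a representation of $M(E)$ by $|\xi_P|^s$ twists its parameter by $\wh\xi_P(|\cdot|^s)$ for a central cocharacter $\wh\xi_P$ of $\LL M$. We write $\LL P=\LL M\cdot\wh U$, where $\wh\xi_P$ has positive weights on $\Lie\wh U$. Bars denote opposite parabolics.

The definition of $\LLC$ in \cite[Theorem 7.1]{LH23} amounts to the following. If $\pi$ is tempered, then $\LLC(\pi)$ is the unique tempered parameter with semisimplification $\LLC^{\semis}(\pi)$. This extends to essentially tempered representations by twisting. If $\pi$ is the Langlands quotient of a standard module $i_P(\tau)$, then $\LLC(\pi)$ is the image of $\LLC(\tau)$.

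\subsection{}\label{ss:induction}
We repeat the definition from the introduction.
\begin{defn*}
A parameter $\varphi$ is \emph{adapted} to an irreducible smooth representation $\pi$ of $G(E)$ if, for every $P=MU$ and every constituent $\tau$ of $r_P(\pi)$, some conjugate of $\varphi$ takes values in $\LL P$ and has projection to $\LL M$ with semisimplification $\LLC^{\semis}(\tau)$.
\end{defn*}
This property is inherited by $\varphi^{\Fss}$, and it is compatible with twisting by characters.
\begin{lem*}
Let $P'=M'U'$ be a parabolic subgroup, and let $\varphi$ be a parameter for $M'$ adapted to $\pi'$. Then $\varphi$ is adapted to every constituent $\pi$ of $i_{P'}(\pi')$.
\end{lem*}
\begin{proof}
Let $\tau$ be a constituent of $r_P(\pi)$. By the geometric lemma \cite[VI.5.1]{Ren10}, we can conjugate $(P,M,\tau)$ so that $M$ and $M'$ contain a common minimal Levi subgroup and $\tau$ is a constituent of $i_{M\cap P'}(\tau')$, for some constituent $\tau'$ of $r_{M'\cap P}(\pi')$. A conjugate of $\varphi$ then lands in $\LL{(M'\cap P)}=\LL{M'}\cap\LL P$, and its projection to $\LL{(M'\cap M)}$ has semisimplification $\LLC^{\semis}(\tau')$. The image of the latter in $\LL M$ is $\LLC^{\semis}(\tau)$.
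\end{proof}

\subsection{}\label{ss:closure}
The Langlands classification turns adaptedness into an inequality.
\begin{lem*}
If $\varphi$ is adapted to $\pi$, then $\varphi^{\Fss}\leq\LLC(\pi)$. Moreover, if $(\lambda,N)$ is a central twist of a tempered parameter, then $H_\lambda\cdot N$ is open in $\cV_\lambda$.
\end{lem*}
\begin{proof}
Let $\pi$ be the Langlands quotient of $i_P(\tau)$, write $\LLC(\tau)=(\lambda,N_\tau)$, and choose a triple for $N_\tau$ in $\Lie\wh M$. Write $\mathfrak q$ for the Lie algebra of $\LL{\ov P}$. Since $\tau$ is a positive twist of a tempered representation, $\mathfrak q=\bigoplus_{s\leq0}\mathfrak q_s$, where $\LLC(\tau)$ acts on $\mathfrak q_s$ by $|\cdot|^s$ times a tempered representation. On the subspace $\mathfrak q_{s,j}$ of $h$-weight $j$, the eigenvalues of $\lambda(\gamma)$ have absolute value $|\gamma|^{s+j/2}$. So $\cV_\lambda\cap\mathfrak q$ lies in the sum of the $\mathfrak q_{s,j}$ with $j=2-2s\geq2$.

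For such $j$, the map $\ad N_\tau:\mathfrak q_{s,j-2}\to\mathfrak q_{s,j}$ is surjective. As $\lambda$ acts semisimply, $\ad N_\tau$ maps $\Lie H_\lambda\cap\mathfrak q$ onto $\cV_\lambda\cap\mathfrak q$. Therefore the orbit of $N_\tau$ under $H_\lambda\cap\LL{\ov P}$ is dense in $\cV_\lambda\cap\mathfrak q$. The same computation with $P=G$ proves the second claim.

Now $\pi$ embeds in $i_{\ov P}(\tau)$, so $\tau$ is a quotient of $r_{\ov P}(\pi)$. Hence we may assume that $\varphi=(\lambda',u,N)$ lands in $\LL{\ov P}$ and that $\lambda'$ projects to $\lambda$. Being semisimple, $\lambda'$ is conjugate to its projection under the unipotent radical of $\LL{\ov P}$. So we may assume that $\lambda'=\lambda$, and then $N$ lies in $\cV_\lambda\cap\mathfrak q$.
\end{proof}

\section{Supports of Eisenstein series}\label{s:eisenstein}
Here we bound the support of a geometric Eisenstein series in the space of all parameters. We first recall how Hecke operators give modules over this space. We then construct highest weight arrows, find the relations that they satisfy, and prove the bound.

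\subsection{}\label{ss:systems}
Let $W$ be an abstract group with a homomorphism to $Q$. Write $R(W)$ for the ring of functions on the affine $\La$-scheme of homomorphisms $W\to\LL G$ over $Q$. Its ring of $\wh G$-invariants is the excursion algebra, whose $\La$-points are the conjugacy classes of semisimple homomorphisms \cite[\S VIII.3]{FS21}.

By a \emph{system} we mean the usual input for excursion operators. This is a linear functor $H$ from $\Rep\wh G$ to vector spaces, together with an action of $W^I$ on $H(V)$ for every finite set $I$ and every $V$ in $\Rep(\LL G)^I$, where $V$ is restricted to the diagonal $\wh G$. The actions must be natural in $V$, linear over $\Rep Q^I$, and compatible with maps of finite sets.

Set $\bH=\bigoplus_VV^\vee\otimes H(V)$, where $V$ runs over irreducible representations of $\wh G$, so that $H(V)=(V\otimes\bH)^{\wh G}$. By \cite{LZ18}, $\bH$ is naturally a $\wh G$-equivariant $R(W)$-module, in such a way that $W^I$ acts on $(V\otimes\bH)^{\wh G}$ through the universal homomorphism. Explicitly, $\bH=H(\mathcal O(\wh G))$, and the matrix coefficients of $\gamma\in W$ on $V$ act by the matrix coefficients of $\gamma$ on $H(V\otimes\mathcal O(\wh G))=V\otimes\bH$.

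\subsection{}\label{ss:hecke}
As in \cite{HHS24,LH26}, write $D(-)$ for the base change to $\La$ of the six-functor formalism of \cite{Sch25}. It satisfies excision, and on $\Bun_G$ it recovers the category and the Hecke operators of \cite{FS21}. Thus
\[
T_V(X)=p_{2!}(p_1^*X\otimes\cS_V),
\]
where $\cS_V$ is the Satake sheaf on the Hecke stack $\Hck_G^I$, the map $p_1$ records the first bundle, and $p_2$ records the second bundle and the legs. We regard $T_V(X)$ as an object of $D(\Bun_G)$ with an action of $W_E^I$.

Write $R=R(W_E)$. For $X$ and $Y$ in $D(\Bun_G)$, the system $V\mapsto\Hom(Y,T_VX)$ gives an $R$-module $\bH(Y,X)$. It has the following properties.
\begin{enumerate}[i)]
\item It is a cohomological functor of $X$.
\item We have $\bH(Y,T_VX)=V\otimes\bH(Y,X)$, with $W_E^I$ acting through the universal homomorphism.
\item The composition $\bH(X,X')\otimes\bH(Y,X)\to\bH(Y,X')$ is $R$-bilinear.
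\end{enumerate}
The last two hold because $T_{V'}T_V=T_{V\boxtimes V'}$ compatibly with the Weil actions.

\subsection{}\label{ss:filtration}
Fix $P=MU$, and write $\mathfrak p:\Bun_P\to\Bun_G$ and $\mathfrak q:\Bun_P\to\Bun_M$ for the projections. The dualizing complex of $\Bun_P$ has a square root $\IC=\mathfrak q^*|\xi_P|^{1/2}[\dim\Bun_P]$, and
\[
\Eis(A)=\mathfrak p_!(\mathfrak q^*A\otimes\IC)
\]
defines a functor $D(\Bun_M)\to D(\Bun_G)$ \cite[\S2.1]{HHS24}. Write $i_1$ for the inclusion of the trivial stratum. For a smooth representation $A$ of $M(E)$, we have $\Eis(i_{1!}A)=i_{1!}i_P(A)$.

For $V$ in $\Rep(\LL G)^I$, write $V=\bigoplus_dV_d$ for the grading given by the diagonal action of $\wh\xi_P$. Each $V_d$ is a representation of $(\LL M)^I$. The next result is a version of a computation in \cite{BG02}, \cite[\S IX.7]{FS21}, and \cite{Ham22}.
\begin{prop*}
The object $T_V\Eis(A)$ has a finite increasing $W_E^I$-equivariant filtration with graded pieces $\Eis(T_{V_d}A)$. It is natural in $A$ and $V$ and compatible with fusion. In particular, if $V$ lies in degrees $\leq d$, we get an arrow
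\[
e_V:T_V\Eis(A)\to\Eis(T_{V_d}A).
\]
These arrows satisfy $e_{V\boxtimes V'}=e_{V'}\circ T_{V'}(e_V)$.
\end{prop*}
\begin{proof}
By base change, $T_V\Eis(A)$ is the $!$-pushforward of $p_1^*(\mathfrak q^*A\otimes\IC)\otimes\cS_V$ from $\Bun_P\times_{\Bun_G}\Hck^I_G$. At each geometric point, the $P$-structure on the first bundle induces one on the second. Let $d$ be the amount by which the degree of the line bundle associated with $\xi_P$ increases. By \cite[Proposition VI.3.1]{FS21}, the function $d$ is upper semicontinuous, and its level sets are the corresponding open and closed parts of $\Hck^I_P$. Excision gives the filtration.

To compute the graded pieces, push forward first along
\[
\Hck^I_P\to\Hck^I_M\times_{\Bun_M}\Bun_P,
\]
where we retain the second $P$-bundle. Locally this map is a base change of $\Gr_P\to\Gr_M$. So on the stratum $d$, it sends $\cS_V$ to the constant term $\cS_{V_{(d)}}[-d](-d/2)$, where $V_{(d)}$ is the summand of $V|_{(\LL M)^I}$ whose Satake sheaf is supported in degree $d$ \cite[\S VI.11, \S IX.7.1]{FS21}. Here the Tate twist is distributed over the legs according to their degrees.

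The two pullbacks of the dualizing complex of $\Bun_P$ to this stratum differ by $[-2d](-d)$, and accordingly $p_2^*\IC=p_1^*\IC[-d](-d/2)$. Hence the graded piece is $\Eis(T_{V_{(d)}}A)$. The same formula shows that twisting $A$ by $|\xi_P|^{1/2}$ twists the diagonal Weil action on $T_{V_{(d)}}A$ by $|\cdot|^{d/2}$. By our normalization of $\wh\xi_P$, this means that $V_{(d)}=V_d$.

The stratification is compatible with fusing legs, and constant terms are compatible with fusion \cite[Proposition VI.9.6]{FS21}. On the iterated Hecke stack, the top stratum of the support is the locus where both modifications have top degree. This gives the last claim.
\end{proof}
After passing to a finite extension $E'$ of $E$ that splits $G$, all of this is also natural for morphisms in $\Rep\wh G$.

\subsection{}\label{ss:kernels}
Let $L$ be the character $\det\Lie\wh U$ of $\LL M$, and from now on let $V$ be its algebraic induction from $\LL{\ov P}$ to $\LL G$. Then $V$ is irreducible under $\wh G$, and its top graded piece is $L$. Write $x_0:V\to L$ for the projection, and regard it as a point of $V^\vee$. The stabilizer of the line through $x_0$ is $\LL{\ov P}$.

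Fix $A$ in $D(\Bun_M)$, and set $E_m=\Eis(T_{L^m}A)$ for $m\geq0$. Proposition \ref{ss:filtration} gives arrows $e_V:T_VE_m\to E_{m+1}$. Write $S=\Sym V$, graded with $V$ in degree $1$. Let $\mathcal P$ be the category of finite direct sums of the graded $\wh G$-equivariant $S$-modules $V'\otimes S(m)$, where $V'$ lies in $\Rep\wh G$ and $m\geq0$. The fiber of $V'\otimes S(m)$ at $x_0$ is naturally the representation $V'\otimes L^m$ of $\wh M$.
\begin{prop*}
There is an exact functor $\Psi:K^b(\mathcal P)\to D(\Bun_G)$, natural in $A$, with the following properties.
\begin{enumerate}[a)]
\item It sends $V'\otimes S(m)$ to $T_{V'}E_m$, naturally in $V'$, and it sends the multiplication map $V'\otimes V\otimes S(m)\to V'\otimes S(m+1)$ to $T_{V'}(e_V)$.
\item It kills every complex whose fiber at $x_0$ is exact.
\end{enumerate}
\end{prop*}
\begin{proof}
We construct $\Psi$ on the level of kernels. Let $\mathcal Y=[L^+P\backslash\Gr_G]$ be the stack over $\Div^1_{E'}$ of modifications, on the formal disk, from a $P$-bundle to a $G$-bundle. For $\cK$ in $D(\mathcal Y)$, set
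\[
\Phi(\cK)=p_{2!}(p_1^*(\mathfrak q^*A\otimes\IC)\otimes\cK).
\]
The Satake category acts on $D(\mathcal Y)$ by convolution, and $\Phi(\cK*\cS_{V'})=T_{V'}\Phi(\cK)$. For the kernels that we use, $\Phi(\cK)$ is a Weil-equivariant object of $D(\Bun_G)$, and we forget the equivariance.

Let $\delta_m$ be the restriction of $\cS_{V^{\otimes m}}$ to the top stratum of its support. In $\Gr_G$ this stratum is one point, which lies on the open Schubert cell of the support. So $\delta_m$ is a rank one skyscraper in degree $-D_m$, where $D_m$ is the dimension of that cell. We have $\Phi(\delta_m)=E_m$, and $\delta_m*\cS_{V'}$ is a shifted translate of $\cS_{V'}$.

We claim that there are no negative Ext groups between the objects $\delta_m*\cS_{V'}$. By descent, we may forget the equivariance. After translating and using the rigidity of the Satake category, it remains to show that
\[
\Hom(\cS_{V'},\delta_k[-i])=\Hom(\delta_k,\cS_{V'}[-i])=0\qquad(k\geq0,\ i>0).
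\]
This follows from the perversity of $\cS_{V'}$: at the point supporting $\delta_k$, its stalk lies in degrees $\leq-D_k$, and its costalk lies in degrees $\geq D_k$. Thus finite direct sums of the $\delta_m*\cS_{V'}$ span an ordinary additive category inside the stable $\infty$-category $D(\mathcal Y)$.

A morphism $V'\otimes S(m)\to V''\otimes S(m+k)$ is the same as a $\wh G$-map $V'\to\Sym^kV\otimes V''$. Send it to
\[
\delta_m*\cS_{V'}\to\delta_m*\cS_{V^{\otimes k}}*\cS_{V''}\to\delta_{m+k}*\cS_{V''},
\]
where the second arrow comes from restricting $\delta_m*\cS_{V^{\otimes k}}$ to its top stratum. These restrictions are transitive. They are also symmetric in the $k$ factors, because they factor through the Cartan component of $V^{\otimes k}$. So we obtain an additive functor on $\mathcal P$. By the claim, it extends to an exact functor $K^b(\mathcal P)\to D(\mathcal Y)$. Let $\Psi$ be its composition with $\Phi$. Then a) holds by construction.

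The stratification of $\mathcal Y$ by degree gives a functorial filtration on $\Psi$, which is finite on each object. The computation in Proposition \ref{ss:filtration} gives
\[
\operatorname{gr}_d\Psi(V'\otimes S(m))=\Eis(T_{(V'\otimes L^m)_d}A).
\]
Since constant terms are monoidal, restricting the first $m$ modifications to their top stratum induces on graded pieces the projection $V'\otimes V^{\otimes m}\to V'\otimes L^m$. So on $\mathcal P$, the functor $\operatorname{gr}_d\Psi$ is an additive functor of the fiber at $x_0$. An exact complex of representations of $\wh M$ is split exact. Therefore $\operatorname{gr}_d\Psi$ kills any complex as in b), for all $d$.
\end{proof}

\subsection{}\label{ss:relations}
Write $\Exc_M$ for the excursion algebra of $W_E$ and $\LL M$. It acts on objects of $D(\Bun_M)$, and this action commutes with Hecke operators. Hence it acts on the $E_m$ and on the functor $\Psi$. For any $Y$ in $D(\Bun_G)$, the arrows $e_V$ and \ref{ss:hecke}.ii) make $\bigoplus_{m\geq0}\bH(Y,E_m)$ a graded module over $R\otimes\Exc_M\otimes S$.

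Let $\varphi$ be a $\La$-point of $R$, and let $\lambda$ be a $\La$-point of $\Exc_M$. Say that $\varphi$ \emph{reduces to} $(\ov P,\lambda)$ if some conjugate of $\varphi$ lands in $\LL{\ov P}$ and has projection to $\LL M$ with semisimplification $\lambda$.
\begin{lem*}
Suppose that $\varphi$ does not reduce to $(\ov P,\lambda)$. Then there exist $n\geq1$ and $r$ in $R\otimes\Exc_M$, independent of $A$ and $Y$, such that $r(\varphi,\lambda)\neq0$ and $r\cdot\Sym^nV$ kills $\bigoplus_m\bH(Y,E_m)$.
\end{lem*}
\begin{proof}
We find two families of elements that kill this module. First, the kernel of the projection from $\Sym^kV$ to its Cartan component kills it, because this kernel has no part of top degree.

Second, let $V'$ in $\Rep(\LL G)^I$ have the same top degree as $V^{\otimes k}$. Let $\alpha:V^{\otimes k}\to V'$ and $\beta:V'\to V^{\otimes k}$ be $\wh G$-maps, and let $\gamma_\bullet$ be in $W_E^I$. Then $\beta\circ\gamma_\bullet\circ\alpha$ defines a map $\wt f:V^{\otimes k}\to R\otimes V^{\otimes k}$. The analogous composition on top graded pieces is an endomorphism of the line $L^k$, so it defines an element $f$ of $\Exc_M$. By Proposition \ref{ss:filtration}, the arrows $e$ intertwine these two compositions. Hence the image of $\wt f(y)-fy$ in $R\otimes\Exc_M\otimes S$ kills the module, for every $y$ in $V^{\otimes k}$.

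Let $J$ be the ideal generated by both families. It is homogeneous and $\wh G$-stable. Suppose that $J$ vanishes at $(\varphi,\lambda,x)$ for some nonzero $x$ in $V^\vee$. The first family cuts out the cone over the orbit of the line through $x_0$. So after conjugating $\varphi$, we can assume that $x=x_0$. Taking $V'=V$ and $\alpha=\beta=\mathrm{id}$ in the second family gives
\[
x_0\circ\varphi(\gamma)=L(\lambda(\gamma))\,x_0.
\]
Thus $\varphi$ lands in $\LL{\ov P}$, and its projection $\varphi_M$ satisfies $L\circ\varphi_M=L\circ\lambda$. The rest of the second family now says that $f(\varphi_M)=f(\lambda)$ for every $f$ as above.

For any irreducible representation $V''$ of $\LL M$ and large $a$, the Borel--Weil theorem shows that $V''\otimes L^a$ is the top graded piece of its algebraic induction from $\LL{\ov P}$. By highest weight theory, $\wh M$-maps between top graded pieces of the same degree lift to $\wh G$-maps. So every excursion operator attached to an exterior product of irreducible representations occurs among the $f$, up to a factor $\prod_iL(\gamma_i)^a$. These operators span $\Exc_M$, so $\varphi_M$ has semisimplification $\lambda$. This contradicts our hypothesis.

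Therefore no such $x$ exists. So for large $n$, the degree $n$ part of $(R\otimes\Exc_M\otimes S)/J$ has zero fiber at $(\varphi,\lambda)$. It is a finite $R\otimes\Exc_M$-module, and Nakayama's lemma supplies $r$.
\end{proof}

\subsection{}\label{ss:support}
It remains to remove the factor $\Sym^nV$.
\begin{thm*}
Suppose that $\varphi$ does not reduce to $(\ov P,\lambda)$. Then there is an element of $R\otimes\Exc_M$ that is nonzero at $(\varphi,\lambda)$ and kills $\bH(\Eis(A),X)$, for all $A$ in $D(\Bun_M)$ and $X$ in $D(\Bun_G)$.
\end{thm*}
\begin{proof}
Let $r$ and $n$ be as in Lemma \ref{ss:relations}. Set $k=\dim V$ and $a=k(n+1)$. Apply \ref{ss:kernels} to $T_{L^{-a}}A$, so that $\Psi(S(a))=\Eis(A)$.

Write $\mathfrak m$ for the irrelevant ideal of $S$. For $0\leq j\leq k$, let $C_j$ be the minimal equivariant graded free resolution of $\mathfrak m^{jn}(a)$. Powers of $\mathfrak m$ have linear resolutions, so the $i$-th term of $C_j$ has the form $V'\otimes S(a-jn-i)$, and it vanishes unless $0\leq i<k$. In particular, $C_j$ is a complex in $\mathcal P$. As $\wh G$ is reductive, the inclusions of ideals lift to equivariant chain maps $g_j:C_{j+1}\to C_j$. All their matrix entries lie in $\Sym^nV$. The cone of $g_j$ is exact away from the origin, so $\Psi(g_j)$ is an isomorphism by Proposition \ref{ss:kernels}.b).

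Let $Y$ be in $D(\Bun_G)$. Filter $\bH(Y,\Psi(C_j))$ by the images of the modules $\bH(Y,\Psi(C_{j,\leq i}))$, where $C_{j,\leq i}$ is the subcomplex of terms of homological degree $\leq i$. This filtration has $k$ steps. By Lemma \ref{ss:relations}, the map $r\cdot\Psi(g_j)$ vanishes on $\bH(Y,-)$ of each shifted term of $C_{j+1}$. By \ref{ss:hecke}.i), it therefore lowers the filtration by one step. So $r^k\cdot\Psi(g_0\circ\dotsb\circ g_{k-1})$ vanishes on $\bH(Y,\Psi(C_k))$. Since the $\Psi(g_j)$ are isomorphisms, $r^k$ kills $\bH(Y,\Eis(A))$.

Taking $Y=\Eis(A)$, we see that $r^k$ kills the identity of $\Eis(A)$. By \ref{ss:hecke}.iii), it kills $\bH(\Eis(A),X)$.
\end{proof}

\section{Jacquet modules of automorphic representations}\label{s:jacquet}
We return to a connected reductive group $G$ over the global function field $F$. In this section, we combine Theorem \ref{ss:support} with the cohomology of shtukas to show that global parameters are adapted to local components.

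\subsection{}\label{ss:shtukas}
Fix a place $v$ and a sufficiently small level $K^v$ away from $v$. For $V$ in $\Rep(\LL G)^I$, write $H(V)$ for the compactly supported intersection cohomology, in degree $0$, of the geometric generic fiber of the corresponding moduli of global $G$-shtukas, with level $K^v$ and infinite level at $v$. For a lattice $\Xi$ in the central idele class group, write $H_\Xi(V)$ for the variant modulo $\Xi$.

By work of V.~Lafforgue and Xue, $H$ and $H_\Xi$ are systems for $W_F$ with commuting smooth $G(F_v)$-actions. There is an equivariant morphism of systems $H\to H_\Xi$. On the trivial representation it is surjective, and $H_\Xi(\mathbf 1)$ contains the $K^v$-invariant cusp forms on $G(F)\Xi\backslash G(\bA)$. See \cite[6.5--6.11]{LH23}.

We use the following theorem of Li-Huerta \cite[Theorem E and the first remark after it]{LH26}. There is an object $X$ of $D(\Bun_{G_{F_v}})$ with isomorphisms
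\begin{equation}\label{eq:igusa}
H(V)\cong H^0(i_1^*T_VX)
\end{equation}
that are natural in $V$, compatible with fusion, and equivariant for $G(F_v)\times W_v^I$. One obtains $X$ from the object $\operatorname{loc}_{Z,!}\La$ of \emph{loc.\ cit.} by restricting to the trivial bundle at the places of $Z$ other than $v$ and taking $K^v$-invariants.

\subsection{}\label{ss:cuspidal}
As in \cite[6.16]{LH23}, a cuspidal automorphic representation is an irreducible summand of the cusp forms on some $G(F)\Xi\backslash G(\bA)$ that lies in one generalized eigenspace of the excursion algebra. The eigenvalue is $\GLC(\Pi)$.
\begin{prop*}
For cuspidal $\Pi$, the parameter $\GLC(\Pi)|_{W_v}$ is adapted to $\Pi_v$.
\end{prop*}
\begin{proof}
Write $\sigma=\GLC(\Pi)$, and choose a copy $\pi$ of $\Pi_v$ inside $\Pi^{K^v}\subseteq\bH_\Xi^{\wh G}$. By Schur's lemma, the submodule $R(W_F)\cdot\pi$ of $\bH_\Xi$ has the form $(R(W_F)/J)\otimes\pi$ for a $\wh G$-stable ideal $J$. Every element of $J^{\wh G}$ vanishes at $\sigma$.

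We claim that all of $J$ vanishes at $\sigma$. Let $W'$ be a finitely generated subgroup of $W_F$. The preimage of $J$ in $R(W')$ defines a closed $\wh G$-stable subset of a scheme of finite type, whose image in the invariant-theoretic quotient contains the class of $\sigma|_{W'}$. So it contains the closed orbit above this class. For large $W'$, the identity component of the Zariski closure of $\sigma(W')$ is independent of $W'$. It is then normal in the reductive closure of $\sigma(W_F)$, hence reductive. Thus the closed orbit is that of $\sigma|_{W'}$. As $R(W_F)$ is the colimit of the $R(W')$, the claim follows.

Therefore $\pi$, with $R(W_F)$ acting through $\sigma$, is a quotient of $R(W_F)\cdot\pi$. The latter lies in the image of $\bH\to\bH_\Xi$. So $\pi$, with $R(W_v)$ acting through $\varphi=\sigma|_{W_v}$, is a subquotient of $\bH$.

Let $P=MU$ be a parabolic subgroup of $G_{F_v}$, let $\tau$ be a constituent of $r_{\ov P}(\pi)$, and set $\lambda=\LLC^{\semis}(\tau)$. Choose a compact open subgroup $K_M$ of $M(F_v)$ with $\tau^{K_M}\neq0$, and let $A$ be the compact induction of its trivial representation. By Bernstein's second adjointness \cite[VI.9.6]{Ren10}, $i_P(A)$ is projective and represents $r_{\ov P}(-)^{K_M}$. So Equation \eqref{eq:igusa} gives
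\[
r_{\ov P}(\bH)^{K_M}=\bH(\Eis(i_{1!}A),X)
\]
as modules over $R(W_v)\otimes\Exc_M$, where $\Exc_M$ acts on the left through the Bernstein center of $M(F_v)$. This module has the nonzero subquotient $\tau^{K_M}$, on which $R(W_v)\otimes\Exc_M$ acts through $(\varphi,\lambda)$. By Theorem \ref{ss:support}, $\varphi$ reduces to $(\ov P,\lambda)$. As $P$ and $\tau$ were arbitrary, we are done.
\end{proof}

\subsection{}\label{ss:automorphic}
An \emph{automorphic representation} is a constituent of the space of automorphic forms. By \cite[Proposition 2]{Lan79}, these are exactly the constituents $\Pi$ of representations $i_P(\Pi_M\otimes\chi)$, where $\Pi_M$ is cuspidal and $\chi$ is a product of complex powers of absolute values of rational characters of $M$. Twisting $\GLC(\Pi_M)$ by the cocycle dual to $\chi$ and composing with $\LL M\to\LL G$ gives a \emph{semisimple parameter of $\Pi$}.
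\begin{thm*}
Let $\sigma$ be a semisimple parameter of an automorphic representation $\Pi$. For every place $v$, the parameter $\sigma|_{W_v}$ is adapted to $\Pi_v$, and $(\sigma|_{W_v})^{\Fss}\leq\LLC(\Pi_v)$. Equality holds for almost all $v$.
\end{thm*}
\begin{proof}
The first two claims follow from Proposition \ref{ss:cuspidal}, Lemma \ref{ss:induction}, and Lemma \ref{ss:closure}. For almost all $v$, the representation $\Pi_v$ is unramified. The tempered part of its Langlands data is then a summand of a unitary unramified principal series. So $\LLC(\Pi_v)$ has zero monodromy, which forces equality.
\end{proof}

\section{Non-semisimple global parameters}\label{s:mixed}
This section uses no automorphic forms beyond the purity theorem of L.~Lafforgue. We fix a semisimple parameter $\sigma$ of $W_F$ and describe how to increase its monodromy, first locally and then globally.

\subsection{}\label{ss:weights}
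Every irreducible continuous representation of $W_F$ that is unramified almost everywhere is pure of some real weight \cite[VII.6--VII.8]{Laf02}. So the representations of $\LL G$ acquire a grading by weight that is compatible with tensor products. It comes from a real cocharacter of $\wh G$ centralized by $\sigma$. In particular, $\fg=\bigoplus_{a\in\mathbb R}\fg_a$ as a Lie algebra, with $\fg_a$ pure of weight $a$.

Write $\fu=\bigoplus_{a\leq-2}\fg_a$, and let $\cU=\exp\fu$. This is a unipotent group normalized by $\sigma$. For any continuous cocycle $c:W_F\to\cU$ that is unramified almost everywhere, $c\sigma$ is a parameter with semisimplification $\sigma$.

Let $\ft\subseteq\fg_{-2}$ be the largest subspace on which $W_F$ acts by $|\cdot|$. Write $\pr:\fg\to\ft$ for the equivariant projection, and write $\ft'$ for its kernel on $\fg_{-2}$.

\subsection{}\label{ss:slice}
Let $v$ be a place, and write $\sigma|_{W_v}=(\lambda,u,N)$. Choose a triple $(N,h,N^-)$ as in \ref{ss:WD} inside $\fg_0$, and set
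\[
\Sigma_v=\cV_\lambda\cap\ker(\ad N^-).
\]
Write $\Sigma_v^u$ for the subspace of vectors fixed by $u$.
\begin{lem*}\hfill
\begin{enumerate}[a)]
\item We have $\ft\subseteq\Sigma_v^u\subseteq\Sigma_v\subseteq\fu$. If $v$ is regular, then $\Sigma_v^u=\Sigma_v$.
\item Every $H_\lambda$-orbit in $\cV_\lambda$ whose closure contains $N$ meets $N+\Sigma_v$.
\end{enumerate}
\end{lem*}
\begin{proof}
By \cite[1.8.4]{Del80}, Frobenius has weight $a-j$ on the subspace of $\fg_a$ of $h$-weight $j$. It has weight $-2$ on $\cV_\lambda$, so $\cV_\lambda\cap\fg_a$ has $h$-weight $a+2$. The kernel of $\ad N^-$ has nonpositive $h$-weights, so $\Sigma_v\subseteq\fu$. The subspace $\ft$ lies in $\cV_\lambda$, is fixed by $u$, and is killed by $\ad N$. It has $h$-weight $0$, so it is also killed by $\ad N^-$. Finally, regularity means that $u$ acts trivially on $\fu$. This proves a).

Taking $\lambda$-eigenspaces in $\fg=[\fg,N]\oplus\ker(\ad N^-)$ gives $\cV_\lambda=[\Lie H_\lambda,N]\oplus\Sigma_v$. So the action map $H_\lambda\times(N+\Sigma_v)\to\cV_\lambda$ is smooth at $(1,N)$, and its image contains a neighborhood of $N$. This proves b).
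\end{proof}
For $n$ in $\Sigma_v^u$, write $\varphi_{v,n}$ for the parameter $(\lambda,u,N+n)$. By a), it equals $c_v\cdot\sigma|_{W_v}$ for a continuous cocycle $c_v:W_v\to\cU$. The map $\pr$ induces an equivariant homomorphism $\cU\to\ft$. Since $\pr$ kills the image of $\ad N$, we have
\begin{equation}\label{eq:residue}
\pr(c_v(x))=t(x)\pr(n)
\end{equation}
for all $x$ in an open subgroup of inertia.

\subsection{}\label{ss:cohomology}
Let $Z$ be a nonempty finite set of places containing those where $\sigma$ ramifies. Write $C$ for the affine curve obtained by removing $Z$, write $\ov C$ for its base change to the algebraic closure of the constant field, and write $W_C$ for its Weil group.
\begin{lem*}
Let $\mathfrak v$ be $\ft'$, or $\fg_a$ for some $a<-2$. Then restriction
\[
H^i(W_C,\mathfrak v)\to\bigoplus_{v\in Z}H^i(W_v,\mathfrak v)
\]
is an isomorphism for all $i$.
\end{lem*}
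\begin{proof}
The cohomology of an affine curve is that of its fundamental group. So the fiber of the restriction map on cochain complexes is the fiber of $\Fr-1$ on $R\Gamma_c(\ov C,\mathfrak v)$. It suffices to show that $1$ is not an eigenvalue of Frobenius there.

The group $H^0_c$ vanishes. The group $H^1_c$ has weights $\leq-1$ by \cite[3.3.4, 3.3.10]{Del80}. The group $H^2_c$ is the space of geometric coinvariants of $\mathfrak v(-1)$. If it had the eigenvalue $1$, then $|\cdot|$ would be a constituent of $\mathfrak v$, which is not the case.
\end{proof}

\subsection{}\label{ss:gluing}
The only obstruction to gluing the $\varphi_{v,n}$ comes from $\ft$.
\begin{prop*}
For each $v$ in $Z$, let $n_v$ be in $\Sigma_v^u$, and suppose that
\begin{equation}\label{eq:reciprocity}
\sum_{v\in Z}\deg(v)\pr(n_v)=0.
\end{equation}
Then there is a continuous cocycle $c:W_C\to\cU$ such that $(c\sigma)|_{W_v}$ is conjugate to $\varphi_{v,n_v}$ for $v$ in $Z$, and to $\sigma|_{W_v}$ for all other $v$.
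\end{prop*}
\begin{proof}
Let $c_v$ be the cocycles from \ref{ss:slice}. We seek a class in $H^1(W_C,\cU)$ that restricts to the class of $c_v$ for all $v$ in $Z$. The group $\cU$ is obtained from its quotient $\ft$ by successive central extensions, first by $\ft'$ and then by the $\fg_a$ for $a<-2$ in decreasing order. We build the class along this tower.

The group $H^1(W_v,\La(1))$ is one-dimensional and is detected on any open subgroup of inertia. The Kummer class of an element of $F_v^\times$ is given there by its valuation times $t$. Since the group of degree zero divisor classes is finite, every degree zero divisor supported on $Z$ has a principal multiple. So Equations \eqref{eq:residue} and \eqref{eq:reciprocity} show that a linear combination of Kummer classes of $Z$-units gives the desired class with values in $\ft$.

Next, let $1\to\mathfrak v\to\cU'\to\cU''\to1$ be a step of the tower, and suppose that we have the desired class with values in $\cU''$. The obstruction to lifting it lies in $H^2(W_C,\mathfrak v)$. It vanishes at each $v$ in $Z$, because $c_v$ provides a local lift, so it vanishes by Lemma \ref{ss:cohomology}. Choose a lift. At each $v$ in $Z$, it differs from the class of $c_v$ by an element of $H^1(W_v,\mathfrak v)$. By Lemma \ref{ss:cohomology} again, one global class corrects all these differences.

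This produces $c$, and cohomologous cocycles give $\cU$-conjugate parameters. For $v$ outside $Z$, the cocycle $c|_{W_v}$ is unramified. It is therefore a coboundary, because Frobenius has no eigenvalue $1$ on $\fu$.
\end{proof}

\section{Local-global compatibility}\label{s:lgc}
We now join the two halves to prove Theorem A, and then examine its hypotheses. Let $\sigma$ be a semisimple parameter of an automorphic representation $\Pi$.

\subsection{}\label{ss:proofA}
Keep the notation of \S\ref{s:mixed}.
\begin{proof}[Proof of Theorem A]
Let $Z$ be a finite set containing the places where $\sigma$ ramifies and those where the inequality of Theorem \ref{ss:automorphic} is strict. Enlarge it to contain $w$ in case a), and the two given places $v_1$ and $v_2$ in case b). For regular $v$ in $Z$, let $\Omega_v$ be the set of $n$ in $\Sigma_v=\Sigma_v^u$ such that $\varphi_{v,n}^{\Fss}=\LLC(\Pi_v)$. It is nonempty by Theorem \ref{ss:automorphic} and Lemma \ref{ss:slice}.b). Choose $n_v$ in $\Omega_v$ for regular $v$ in $Z$, and set $n_v=0$ for the other $v$ in $Z$.

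In case a), replace $n_w$ with the element of $\ft\subseteq\Sigma_w^u$ that makes Equation \eqref{eq:reciprocity} hold.

In case b), Lemma \ref{ss:closure} shows that $\Omega_{v_i}$ is open and dense in $\Sigma_{v_i}$ for $i=1,2$. As $\pr$ maps $\Sigma_{v_i}$ onto $\ft$, the set $\deg(v_i)\pr(\Omega_{v_i})$ contains a dense open subset of $\ft$. The sum of two dense open subsets of a vector space is the whole space. So we can choose $n_{v_1}$ in $\Omega_{v_1}$ and $n_{v_2}$ in $\Omega_{v_2}$ to make Equation \eqref{eq:reciprocity} hold.

In both cases, Proposition \ref{ss:gluing} yields a cocycle $c$, and $\wt\sigma=c\sigma$ has the required properties.
\end{proof}
The construction does not change the unipotent parts of Frobenius. So wherever $\sigma$ is Frobenius-semisimple, Equation \eqref{eq:full} holds without the superscript.

\subsection{}\label{ss:pure}
If $\fu=0$, then every place is regular and $\wt\sigma=\sigma$. Varying $w$ shows that $(\sigma|_{W_v})^{\Fss}=\LLC(\Pi_v)$ for all $v$. This applies when $\sigma$ is pure of weight $0$. Then $(\sigma|_{W_v})^{\Fss}$ is tempered by \cite[1.8.4]{Del80}, so \ref{ss:LLC} shows that $\Pi_v$ is tempered for all $v$.

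\subsection{}\label{ss:optimal}
The next result explains the two exceptions in Theorem A.
\begin{prop*}\hfill
\begin{enumerate}[a)]
\item There is an automorphic representation of $\GL_2(\bA)$, with all places regular and one tempered component, for which no parameter satisfies Equation \eqref{eq:full} at every place.
\item Suppose that Theorem A.a) holds for all general linear groups over $F$ at all places $v\neq w$. Then every irreducible continuous representation $\rho$ of $W_F$ that is unramified almost everywhere is Frobenius-semisimple at each unramified place.
\end{enumerate}
\end{prop*}
\begin{proof}
For a), take the constituent of the induction of $|\cdot|^{1/2}\boxtimes|\cdot|^{-1/2}$ that is Steinberg at one place $v$ and trivial elsewhere. By the Chebotarev density theorem, a matching parameter would have constituents $|\cdot|^{\pm1/2}$. Its nonzero monodromy at $v$ would make it an extension of $|\cdot|^{-1/2}$ by $|\cdot|^{1/2}$, with class in $H^1(W_F,\La(1))$ ramified exactly at $v$. But the residues of such a class, weighted by the degrees of the places, sum to zero.

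For b), twist $\rho$ to have weight $0$, let $n$ be its dimension, and let $v$ be an unramified place. Choose characters $\chi_1,\dotsc,\chi_n$ of $W_F$ of weight $0$ that are geometrically distinct, are unramified at $v$, and take the eigenvalues of $\rho(\Fr_v)$ as their values on $\Fr_v$. Constant twists of suitable Artin--Schreier characters will do. By \cite{Laf02}, the representation $\sigma=\rho\oplus\bigoplus_i\chi_i|\cdot|$ is the semisimple parameter of a representation of $\GL_{2n}(\bA)$ induced from a cuspidal one. This induction has a constituent $\Pi$ such that $\Pi_v$ is induced from $n$ twists of the Steinberg representation of $\GL_2$.

Let $\wt\sigma$ have semisimplification $\sigma$ and satisfy Equation \eqref{eq:full} at $v$. By \cite[3.4.1]{Del80}, it has a subrepresentation $\rho'$ of weight $-2$ with quotient $\rho$, and $\rho'$ is geometrically semisimple. As the $\chi_i$ are geometrically distinct, $\rho'=\bigoplus_i\chi_i|\cdot|$. The monodromy operator at $v$ has rank $n$, so it gives an isomorphism $\rho|_{W_v}\cong\bigoplus_i\chi_i|_{W_v}$.
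\end{proof}

\section{Applications}\label{s:applications}
In this last section, $G$ is again a connected reductive group over a local field $E$ of positive characteristic. We obtain Theorem B and Theorem C by globalizing discrete series.

\subsection{}\label{ss:globalize}
The globalization used in \cite{GHS21,LH23} controls only the cuspidal support of the local component. By \ref{ss:pure}, it in fact controls the component itself.
\begin{lem*}
Let $\delta$ be an irreducible $L^2$ representation of $G(E)$ with finite order central character. Then $\delta$ is a local component of a cuspidal automorphic representation, of some group over a global function field, whose parameter is pure of weight $0$.
\end{lem*}
\begin{proof}
Let $f_\delta$ be a pseudo-coefficient of $\delta$. Among irreducible tempered representations on which the radical of $G$ acts as it does on $\delta$, only $\delta$ has nonzero trace on $f_\delta$ \cite[\S8.1]{GLo18}. The proof of \cite[Theorem 7.1]{LH23} applies Beuzart-Plessis's lemma \cite[Lemma A.1]{GHS21} to $f_\delta$. It yields a cuspidal $\Pi$ with pure parameter, and a place $v$ with completion $E$, such that $\Pi_v$ has this character on the radical and has nonzero trace on $f_\delta$. The weight is $0$ because the central character has finite order. By \ref{ss:pure}, $\Pi_v$ is tempered, so $\Pi_v\cong\delta$.
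\end{proof}

\subsection{}
We can now characterize $\LLC$.
\begin{proof}[Proof of Theorem B]
By Lemma \ref{ss:globalize}, Proposition \ref{ss:cuspidal}, and \ref{ss:pure}, the parameter $\LLC(\delta)$ is adapted to $\delta$ whenever $\delta$ is $L^2$ with finite order central character. Twisting extends this to all essentially $L^2$ representations. Any irreducible $\pi$ is a constituent of some $i_P(\delta)$, where $\delta$ is essentially $L^2$ and $\LLC(\pi)$ is the image of $\LLC(\delta)$. So $\LLC(\pi)$ is adapted to $\pi$ by Lemma \ref{ss:induction}, and it is the largest such parameter by Lemma \ref{ss:closure}. Finally, the definition of adaptedness uses the isomorphism $\La\cong\mathbb C$ only to choose a square root of the residue cardinality.
\end{proof}

\subsection{}
The statement on induced representations follows.
\begin{proof}[Proof of Theorem C]
By Theorem B and Lemma \ref{ss:induction}, the parameter $\LLC(\tau)$ is adapted to $\pi$. Hence $\LLC(\tau)\leq\LLC(\pi)$ by Lemma \ref{ss:closure}.

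Suppose that $i_P(\tau)$ is a standard module. Its Langlands quotient occurs once, and every other constituent has a strictly smaller Langlands exponent \cite[XI.2.13]{BW00}. By \ref{ss:LLC}, this exponent is determined by the parameter, so the other constituents have strictly larger parameters. There are no such parameters if the orbit of $\LLC(\tau)$ is open.
\end{proof}

\end{document}
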